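\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Ll}{{\mathcal L}}
\newcommand{\Ww}{{\mathcal W}}
\newcommand{\p}{{\partial}}
\newcommand{\om}{{\omega}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\QS}{Q\Sigma}

\begin{document}

\title{Hamiltonian Systems with Finitely Many Periodic Points on Rational Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which rational symplectic 4-manifolds with rational symplectic class carry a Hamiltonian diffeomorphism with finitely many periodic points. They are exactly the toric ones, so the Conley conjecture holds on all the others. No nondegeneracy is assumed. The proof extracts from the Floer theory of the iterates a nondegenerate maximum, and then all of the fixed point data of a Hamiltonian circle action.
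\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper concerns Hamiltonian diffeomorphisms with only finitely many periodic points. The basic example is an irrational element of a Hamiltonian circle action with isolated fixed points. We ask whether a manifold carrying such a map must carry such an action.

Circle actions are restrictive: McDuff \cite{mc} showed that they exist only on uniruled manifolds. Chance \cite{ch} studied how much of this rigidity survives for Hamiltonian loops with a fixed maximum on a 4-manifold. The Chance--McDuff conjecture predicts that a single map with finitely many periodic points already forces a nonzero Gromov--Witten invariant. That prediction cannot tell one rational surface from another, since all of them are uniruled. Here we find the exact criterion.

\begin{defn}
A rational surface is a symplectic 4-manifold $(M,\om)$ which is $S^2\times S^2$ or a blow up of $\C P^2$ at $r\ge0$ points. The form $\om$ is rational if a positive multiple of $[\om]$ is integral. The Conley conjecture holds on $(M,\om)$ if every Hamiltonian diffeomorphism has infinitely many periodic points.
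\end{defn}

Our main result is the following classification.

\begin{theorem}\label{main}
Let $(M,\om)$ be a rational surface with $\om$ rational. The following are equivalent.
\begin{enumerate}
\item Some Hamiltonian diffeomorphism of $M$ has finitely many periodic points.
\item $M$ has a Hamiltonian circle action with isolated fixed points.
\item $(M,\om)$ is toric.
\end{enumerate}
\end{theorem}

The implications (3)$\Rightarrow$(2)$\Rightarrow$(1) are elementary, and (2)$\Rightarrow$(3) is due to Karshon \cite{ka}. We prove (1)$\Rightarrow$(3). On a toric surface $c_1\cdot[\om]$ is the perimeter of the moment polygon, and equal blow ups of $\C P^2$ at four or more points are never toric \cite{kk1,pi}. So we obtain:

\begin{cor}
Let $\om$ be rational. The Conley conjecture holds on every blow up of $\C P^2$ at $r\ge4$ points of equal size, and on every rational surface with $c_1\cdot[\om]\le0$.
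\end{cor}

Small equal blow ups do have Hamiltonian circle actions \cite{kk1}, so the conjecture can hold in the presence of one. Since every rational surface has some toric form, we also see that its validity is not a deformation invariant.

Ginzburg and G\"urel \cite{gg3} proved the Conley conjecture when no spherical class has both positive area and positive Chern number. They pointed out that all known manifolds on which it fails have a circle action with isolated fixed points. Shelukhin \cite{sh1} showed that when quantum cohomology is semisimple, a map with finitely many periodic points is a pseudo-rotation, meaning that its Floer differentials vanish; see also \cite{al}. Pseudo-rotations in turn force holomorphic spheres \cite{cgg1,cgg2,sh2,bswx}. The earlier result closest to ours is that of Seidel and Wilkins \cite{sw}, who computed a quantum Steenrod square to show that the monotone cubic surface has no pseudo-rotation. We use the same operations, but to reconstruct an action. Let $\chi$ be the Euler characteristic of $M$.

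\begin{defn}\label{formal}
A formal circle action on $(M,\om)$ is a set $Y$ of $\chi$ elements, each with a class $\sigma_y\in H_2(M;\Z)$ and two coprime nonzero integer weights $w_y,w'_y$, subject to the following conditions, where $\mu_y=-\om(\sigma_y)$.
\begin{enumerate}
\item[(a)] $\mu$ is least at a single element $y_0$, with positive weights, and greatest at a single element $y_\infty$, with negative weights. The other elements have weights of opposite signs.
\item[(b)] The weights other than $\pm1$ can be paired off, $N>0$ at $y$ with $-N$ at $y'$, so that $\mu_y<\mu_{y'}$ and $\sigma_y\equiv\sigma_{y'}$ mod $N$.
\item[(c)] $c_1(\sigma_y)-w_y-w'_y$ is independent of $y$.
\item[(d)] For all $D,E\in H^2(M;\Z)$,
\[
\sum_y\frac1{w_yw'_y}=0,\qquad \sum_y\frac{D(\sigma_y)}{w_yw'_y}=0,\qquad \sum_y\frac{D(\sigma_y)E(\sigma_y)}{w_yw'_y}=D\cdot E.
\]
\end{enumerate}
\end{defn}

For a true action the $\sigma_y$ record the classes of the constant sections of the associated Hamiltonian fibration over $S^2$, and (d) is the localization formula.

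\begin{theorem}\label{data}
Let $M$ be a blow up of $\C P^2$ at $r\ge2$ points, with $[\om]$ integral and primitive. If $M$ has a Hamiltonian diffeomorphism with finitely many periodic points, then it has a formal circle action.
\end{theorem}

Rationality of $\om$ makes the action spectrum discrete, and this is used throughout. We prove nothing here about irrational forms or about other 4-manifolds.

Several ideas are borrowed. Zero energy pairs of pants, and the compact group generated by the rotation numbers, were used in \cite{cgg1}. Comparing Steenrod operations with the action filtration is the method of \cite{sh2,cgg2,bswx}. The Floer class of our maximum plays the part of the Seidel element in \cite{mt,mc}.

The paper has four further sections. Section \ref{polygons} deduces Theorem \ref{main} from Theorem \ref{data}. Section \ref{floer} sets out the quantum and Floer cohomology we need. Section \ref{maxima} produces the maximum, the weights and the congruences. Section \ref{localization} proves the localization formula, and ends with the proof of Theorem \ref{data}.

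\section{Formal Circle Actions}\label{polygons}

\subsection{Delzant Polygons}
The following is a formal version of Karshon's construction \cite{ka}. Call the pairs in Definition \ref{formal}(b) links.

\begin{lemma}\label{delzant}
Given a formal circle action, there is a Delzant polygon with vertex set $Y$ in which $y$ has height $\mu_y$, the primitive edge vectors at $y$ have vertical components $w_y,w'_y$, and the edges of weight at least $2$ are the links.
\end{lemma}

\begin{proof}
By (c), the remaining weights $w'$ at the two ends of a link of weight $N$ agree mod $N$. Attach to the link the number $\kappa=n/N\in(0,1)$ with $nw'\equiv1$ mod $N$. For generic $c$ between the extreme heights put
\[
\eta(c)=\sum_{\mu_y<c}\frac1{w_yw_y'},\qquad L(c)=\eta(c)-\sum\kappa,\qquad U(c)=L(c)+\sum 1,
\]
where the last two sums run over the links crossing height $c$. Then $U=1$ just above $y_0$, and by (d), $L=-1$ just below $y_\infty$.

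Consider an intermediate element with weights $(-a,b)$. Its outgoing number, read as $0$ when $b=1$, is $\kappa-1/ab$ if $a\ge2$ and $1-1/b$ if $a=1$. So $L$ drops by one exactly when $a=1$, and $U$ drops by one exactly when $b=1$. Hence
\begin{equation}\label{two}
\#\{\text{links crossing }c\}+\#\{\text{intermediate $y$ above $c$ with }a=1\}=(U-L)+(L+1)\le2.
\end{equation}

Draw two strands upward from $y_0$, with outward slopes having denominators $w_{y_0},w'_{y_0}$ and sum $1/w_{y_0}w'_{y_0}$. An element with $a\ge2$ is placed on the strand carrying its link. By \eqref{two}, the elements at a given height with $a=1$ can be placed on distinct strands of integer slope. At each element decrease the slope by $1/ab$; the new slope has denominator $b$. The width between the strands has derivative $\eta$, so it is concave, and by (d) it vanishes at $y_\infty$. The resulting polygon is Delzant at every vertex.
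\end{proof}

\subsection{Proof of Theorem \ref{main}}
Rational surfaces with $b_2\le2$ are toric. So assume that $M$ is as in Theorem \ref{data}, and let $X$ be the toric manifold given by Lemma \ref{delzant}. Consider the lattice of functions $f:Y\to\Z$, modulo constants, such that $\sum f(y)/w_yw'_y=0$ and $f(y)\equiv f(y')$ mod $N$ along each link. Give it the form $\sum f(y)f'(y)/w_yw'_y$.

Restriction to the fixed points of the vertical circle embeds $H^2(X;\Z)$ isometrically in this lattice, with full rank. The embedding is onto, because the spheres over the edges generate $H_2(X;\Z)$. With the appropriate sign it sends the symplectic class to $-\mu$ and $c_1$ to $w+w'$. By Definition \ref{formal}, the map $D\mapsto D(\sigma_y)$ embeds the unimodular lattice $H^2(M;\Z)$ isometrically in the same lattice, so it is onto as well. We get an isometry $H^2(M;\Z)\cong H^2(X;\Z)$ preserving $[\om]$ and $c_1$. In particular $c_1\cdot[\om]>0$.

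Among the classes $E$ of positive area with $E^2=-1$ and $c_1(E)=1$, choose one of least area. The class $-c_1-E$ has negative area, so by wall crossing and Taubes' theorem \cite{ll,ta}, $E$ is represented by a $J$-holomorphic curve for generic $J$. Since $E^2<0$, one component is an exceptional sphere, and by minimality it is the whole curve. This applies in both $M$ and $X$.

Blow down $E$ in both manifolds and repeat; $c_1\cdot[\om]$ stays positive. We end at $\C P^2$ or $S^2\times S^2$, with the same symplectic class on both sides. Symplectic forms on these manifolds are determined by their classes, and their blow ups are determined by the sizes \cite{mc1}. Thus $M$ is symplectomorphic to $X$. \qed

\section{Quantum and Floer Cohomology}\label{floer}

From now on $M$ is as in Theorem \ref{data}. Write $\Gamma=H_2(M;\Z)=H^2(M;\Z)$. It has rank $\chi-2$, and $c_1^2=12-\chi$.

\subsection{Quantum Cohomology of Rational Surfaces}
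Let $\Lambda$ be the ring of integer series $\sum_{A\in\Gamma}a_AQ^A$ with finitely many terms below each area, and let $v$ denote the least area occurring. Put $QH=H^*(M;\Lambda)$. We halve all degrees, so $Q^A$ has degree $c_1(A)$. A \emph{coefficient field} is a complete discretely valued field $\K$ of characteristic $p$ with a continuous homomorphism $\Lambda\to\K$ such that $v(Q^A)=\om(A)$. An example is the completion $\K_p$ of the fraction field of $\F_p[\Gamma]$.

A class $A\ne0$ contributing to the quantum product pairs nonnegatively with every fiber class and with every exceptional class $E\ne A$. If $A\cdot E=0$, its invariants are those of the blow down \cite{gp}. The next lemma is Bayer's degeneration \cite{ba}.

\begin{lemma}\label{bayer}
Suppose $[\om]-sc_1=cF+\sum\epsilon_iE_i$, where $c\ge0$, $\epsilon_i>0$, the $E_i$ are orthogonal exceptional classes, and $F$ is a fiber class orthogonal to them. Let $X$ be the blow down along the $E_i$, and adjoin a scalar $q$ of valuation $s$. Then
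\[
1,\quad q^{-1}H^2(X),\quad q^{-2}pt,\quad Q^{-E_i}E_i
\]
span a ring over the scalars of nonnegative valuation. Modulo positive valuation, this ring is the product of rank one factors, spanned by the idempotents $Q^{-E_i}E_i$, and of the quantum cohomology of $X$ counting only the classes with $cF\cdot A=0$.
\end{lemma}

\begin{proof}
A contribution of $A\notin\{E_i\}$ to a structure constant has valuation $cF\cdot A+\sum\epsilon_iE_i\cdot A$, increased by $\epsilon_i$ for each input $E_i$ and decreased by $\epsilon_j$ for an output $E_j$. For inputs other than $1$, the output $E_j$ requires $E_j\cdot A\ge1$. So the valuation is nonnegative, and it is positive if some input is an $E_i$. The class $E_i$ contributes only the term $Q^{E_i}E_i$ of $E_i*E_i$.
\end{proof}

\begin{prop}\label{field}
For every $p$, the algebra $QH\otimes\K_p$ is a product of separable fields. Moreover there is a coefficient field $\K$ for which this is also true, with a projection $\pi:QH\otimes\K\to L$ onto a field factor, such that one of the following holds.
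\begin{enumerate}
\item[(i)] $v(L^\times)\ne v(\K^\times)$.
\item[(ii)] $\K=\K_p$, and $v(\pi(D)^p-Q^A)>\om(A)$ for some $D\in H^2(M;\Z)$ and some primitive $A\in\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
We may take $[\om]=\lambda H-\sum\delta_iE_i$ in reduced form \cite{kk2}: the $\delta_i$ are nonincreasing and $\delta_1+\delta_2+\delta_3\le\lambda$, with $\delta_3=0$ if $r=2$. Put $F=H-E_1$. Let $\mathfrak d$ be the discriminant of $QH$. It is a homogeneous series, unchanged by deformation of $\om$.

On the one point blow up, the quantum powers of $F$ satisfy $F^4+Q^{E_1}F^3=Q^{2E_1+F}$, so the discriminant there is $256Q^F+27Q^{2E_1}$ up to a unit. By Lemma \ref{bayer}, the same binomial is the leading part of $\mathfrak d$ whenever $\delta_1=\lambda/3>\delta_2$. Thus $\mathfrak d$ is nonzero modulo every prime, which is the first claim.

\emph{Case $\delta_1<\lambda/3$.} Apply Lemma \ref{bayer} with $s=\lambda/3$ and $X=\C P^2$. One factor of the reduction satisfies $H^3=Q^H$. A field factor lying over it satisfies (ii) with $p=3$.

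\emph{Case $\delta_1>\lambda/3$.} Take $s=\om(F)/2$, so that $[\om]-sc_1=(\delta_1-s)F+\sum_{i\ge2}(s-\delta_i)E_i$. Only $\delta_2$ can exceed $s$. If it does, replace $E_2$ by $F-E_2$, and the coefficient of $F$ becomes $\delta_1-\delta_2$. So Lemma \ref{bayer} applies. If $c=0$ then $X=S^2\times S^2$, where the other ruling $D$ satisfies $D^2=Q^F$. If $c>0$, only classes in the fibers are counted. Then $pt$ and $F^\perp$ span an ideal, modulo which $D^2=Q^F$ for any $D$ with $D\cdot F=1$. Either way (ii) holds with $p=2$.

\emph{Case $\delta_1=\lambda/3$.} Decreasing $\delta_2,\dots,\delta_r$ slightly, we see that the binomial above is a face of the leading part of $\mathfrak d$. So in $\overline\F_5[\Gamma]$ that leading part is not a unit times a square. Hence it vanishes to some odd order $n$ along a suitable arc $\beta:\Gamma\to\overline\F_5[[\tau]]^\times$. Take $\K=\overline\F_5((\tau))$ and $Q^A=\beta(A)\tau^{2n\om(A)}$. Then $\mathfrak d$ has odd order in $\tau$, so some factor is ramified, and (i) holds.
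\end{proof}

Let $u$ have degree one. Series in $u$ will always have coefficients with valuations bounded below. The quantum connection is $\nabla_D=u\p_D+D*$, where $\p_DQ^A=(D\cdot A)Q^A$. Seidel and Wilkins \cite{sw} construct operators $\QS_x$ on $(QH/p)[[u]]$, additive in $x\in QH/p$, which commute with $\nabla$ and satisfy
\[
\QS_{Q^Ax}=Q^{pA}\QS_x,\qquad \QS_x\QS_{x'}=\QS_{x*x'},\qquad \QS_x\equiv x^p*\ \bmod u.
\]
For $p$ odd and $x\in H^{2j}(M;\F_p)$, the operator $\QS_x$ is cup product with $(-u^{p-1})^jx$ plus terms of positive area. Put $\St(x)=\QS_x(1)$.

\subsection{The Floer Bases}
Let $\phi$ be a Hamiltonian diffeomorphism with finitely many periodic points. Replacing it by an iterate, we assume that they are all fixed, and that no eigenvalue of $d\phi$ at a fixed point is negative or a root of unity other than $1$.

The next proposition collects the Floer theory we quote. The sources identify cappings with the same area and Chern number. We do not, and so we weight the same curves by their classes in $\Gamma$. Compactness and transversality are unaffected.

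\begin{prop}\label{basis}
There is a set $Y$ of $\chi$ generators, each attached to a fixed point, and for each $k\ne0$ a homogeneous $\Lambda$-basis $\{y^k\}_{y\in Y}$ of $QH$, with $\{y^{-k}\}$ Poincar\'e dual to $\{y^k\}$, having the following properties.

\smallskip\noindent
{\rm(F0)} The degree of $y^k$ is $d_y(k)-k\Delta_y$, where $\Delta_y$ is a constant,
\[
d_y(k)=c_y+\sum_i\{k\theta_{y,i}\}\quad(k>0),\qquad d_y(-k)=2-d_y(k).
\]
Here $\{\cdot\}$ is the fractional part, $c_y\ge0$ is an integer, and the $\theta_{y,i}$ are the irrational rotation numbers of the fixed point, at most $2-c_y$ in number. We call $y$ elliptic if there are two, and neutral if $d_y\equiv1$. Only neutral, nonelliptic generators can share a fixed point.

\smallskip\noindent
{\rm(F1)} Let $-\alpha_y$ be the action of the fixed point, let $N_k(\sum\lambda_yy^k)=\min(v(\lambda_y)+k\alpha_y)$, and let $N_0=v$. Then $N_{k+l}(x*x')\ge N_k(x)+N_l(x')$ for all $k,l$. The amount by which a term exceeds such a bound is its energy. Classes in $H^{>0}(M)$ act on each $y^k$ with positive energy.

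\smallskip\noindent
{\rm(F2)} For $k,l,k+l\ne0$, a zero energy term in a product of two generators has class $A=0$ and involves a single fixed point. If $y$ is elliptic, the zero energy part of $y^k*y^l$ is $y^{k+l}$ when $d_y(k)+d_y(l)=d_y(k+l)$, and is zero otherwise.

\smallskip\noindent
{\rm(F3)} For each prime $p$ there is a homogeneous basis $\{\hat y^{pk}\}$ of $(QH/p)[[u]]$ such that, giving $\hat y^{pk}$ norm $pk\alpha_y$ and $u$ valuation zero,
\[
\St(y^k)=C_yu^{\nu_y}\hat y^{pk}+(\text{terms of positive energy}),\qquad \nu_y=pd_y(k)-d_y(pk),\quad C_y\in\F_p^\times.
\]
At $u=0$ it reduces to $\{y^{pk}\}$, up to a constant change of basis among generators sharing a fixed point. For elliptic $y$ we have $C_y=(\pm1)^{\nu_y}\prod_i\lfloor p\{k\theta_{y,i}\}\rfloor!$, with a universal sign.
\end{prop}

\begin{proof}
The Floer complex of $\phi^k$ has a filtered model generated by the local Floer homologies \cite{sh1,al}, whose ranks do not depend on $k$ \cite{gg2}. Work over $\K_p$. Semisimplicity bounds the length of every finite bar independently of $k$, while passing from $k$ to $pk$ multiplies the total length of the finite bars by at least $p$ \cite{sh1,al}. So by Proposition \ref{field} there are no finite bars. As this holds for all $p$, the integral local homologies are free, of even degree and of total rank $\chi$. The PSS isomorphism, with iterated cappings, now gives the bases.

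The local homology of a fixed point is that of a generating function on the totally degenerate directions, shifted by the Conley--Zehnder index of the other directions \cite{gg2}. In dimension four, even degree leaves only a local extremum, which has rank one, or homology with $d_y\equiv1$. This gives (F0).

(F1) is the triangle inequality for spectral invariants, together with the strict Lusternik--Schnirelmann inequality \cite{gg1}. Zero energy pairs of pants are constant \cite{gg3}, and at a nondegenerate point those of index zero are regular \cite{cgg1}. This gives (F2). The equivariant PSS isomorphism and its inverse shift action by a bounded amount, and identify $\St$ with the equivariant pants product. That product is filtered, and its zero energy part is local and invertible once $u$ is inverted \cite{se,sz,sh1,bx,bswx}. This gives (F3), with $\nu_y$ determined by degree.

It remains to find the coefficients at an elliptic point. The local counts do not change when the germ is deformed, with constant eigenvalues, to a linear rotation of $\C^2$. The equations are then complex linear, and with complex orientations the coefficient in (F2) is $+1$. In (F3) the operator is $\Z/p$-equivariant and injective, so the count is the equivariant Euler class of its cokernel. On each factor $\C$ it is the Cauchy--Riemann operator of a line bundle on $\C P^1$ of degree $-n-1$, where $n=\lfloor p\{k\theta\}\rfloor$. The action on the fiber at the branch point $z=0$ is trivial. So the cokernel is spanned by $z^{-1},\dots,z^{-n}$, and its Euler class is $n!(\pm u)^n$.
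\end{proof}

\section{Nondegenerate Maxima}\label{maxima}

\subsection{Recurrence}
Map $\Z$ to a torus by the coordinates $k(\alpha_y-\alpha_{y'})$ for all $y,y'$, and $k\theta_{y,i}$ for $y$ not neutral, all taken mod $1$. Let $G$ be the closure of the image. Passing to an iterate again, we may assume that $G$ is connected, and that $\theta_{y,1}+\theta_{y,2}$ is irrational for each elliptic $y$ which is not neutral.

If $k$ is near the identity of $G$, then $d_y(k)$ is near an integer $j_y(k)\in\{0,1,2\}$. If $k$ is near enough, then $j_y(pk)=j_y(k)$ and $\nu_y=(p-1)j_y(k)$.

\begin{prop}\label{recur}
For every $k\ne0$ sufficiently near the identity there are $y,y'$ with $j_y(k)=j_{y'}(-k)=0$, such that the valuation of the coefficient of $1$ in $y^k*y'^{-k}$ is the integer nearest to $k(\alpha_y-\alpha_{y'})$.
\end{prop}

\begin{proof}
Work over the field $\K$ of Proposition \ref{field}. Let $\rho=\dim L$, and let $\bar N_k$ be the quotient of $N_k$ on $L$.

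\emph{Step 1.} We argue as in \cite{ep}. Put $\beta_k=\bar N_k(1_L)$. Any norm on $L$ is equivalent to its valuation. So (F1), applied to $x$ and $x^{-1}$, gives $\bar N_k(x)=v(x)+\beta_k+O(1)$, uniformly in $k$ and $x$. Also $\beta_{k+l}\ge\beta_k+\beta_l$. The restriction $N_{-k}|_L$ is dual to $\bar N_k$ and equals $\bar N_{-k}+O(1)$, so $\beta_k+\beta_{-k}=O(1)$. Therefore, for some constant $\beta$,
\begin{equation}\label{quasi}
\bar N_k(x)=v(x)+k\beta+O(1).
\end{equation}
This persists after a finite extension of $\K$, with $v(x)$ the least valuation of an eigenvalue of $x$. In particular the operator norm $o_k(x)=\min_{x'}(\bar N_k(xx')-\bar N_k(x'))$ equals $v(x)+O(1)$.

Call a $\rho$-element set $I\subset Y$ a \emph{$k$-frame} if it minimizes $v(\det(\pi y^k)_{y\in I})-k\sum_I\alpha_y$. By Cramer's rule, the $\pi y^k$ with $y\in I$ then form an orthogonal basis for $\bar N_k$, with norms $k\alpha_y$.

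\emph{Step 2.} Suppose no $k$-frame contains a generator with $j_y(k)=0$. We claim that
\begin{equation}\label{opnorm}
o_{pk}(x^p)=p\,o_k(x).
\end{equation}
The operator $\Pi=\QS_{1_L}$ is a projector of rank $\rho$ over the ring of bounded series in $u$, which is a principal ideal domain. Let $\zeta$ and $\hat\zeta$ generate the top exterior powers of $L$ and of the image of $\Pi$. Let $\det$ and $\widehat\det$ be the corresponding determinants, composed with $\pi$ and $\Pi$. There is a series $f$, independent of $k$, with
\[
\St(\zeta)=f\hat\zeta,\qquad \widehat\det\circ\St=f\cdot{\det}^p.
\]
Write $\ord$ for the least power of $u$ at which a series attains its least valuation, and put $j(I)=\sum_Ij_y(k)$. By (F3) and the second identity, the determinants $\widehat\det(\hat y^{pk})_{y\in I}$ of least energy are those of the frames, and for these
\[
0\le\ord\widehat\det(\hat y^{pk})_{y\in I}=\ord f-(p-1)j(I).
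\]
By duality, the frames also index the leading coefficients of $\zeta$ in the basis $y^{-k}$. So the first identity gives $\ord f\le(p-1)(2\rho-j(I))$. As $j(I)\ge\rho$, we find that $j_y=1$ on each frame $I$ and that the order above is zero.

By Cramer's rule the $\Pi\hat y^{pk}$, $y\in I$, are then an orthogonal basis for the quotient norm, and they remain so at $u=0$. In these bases $\St$ is $u^{p-1}\operatorname{diag}(C_y)$ plus terms of positive energy. Since $\QS_x\St(x')=\St(xx')$, the leading part of the matrix of $\QS_x$ is independent of $u$ and has norm $p\,o_k(x)$. Setting $u=0$ gives \eqref{opnorm}.

\emph{Step 3.} Fix a large $n$, and take $k$ very near the identity. Suppose the hypothesis of Step 2 holds for $p^ik$ whenever $n\le i<2n$. Then \eqref{opnorm} and Step 1 give $o_{p^nk}(x)=v(x)+O(p^{-n})$.

In case (i) of Proposition \ref{field} choose $x$ with $v(x)\notin v(\K^\times)$. This is a contradiction, because all operator norms $o_{p^nk}$ are close to $v(\K^\times)$. In case (ii) let $a^p=Q^A$ and $x=\pi(D)-a$, so that $v(x)>v(a)$. The elements $1,a$ are orthogonal over $\K_p$, so $o_{p^nk}(x)\le v(a)$. This is again a contradiction.

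\emph{Step 4.} So for some $i\in[n,2n)$, a $p^ik$-frame contains a generator $y$ with $j_y=0$. By (F3) at $u=0$, the power $(y^k)^{p^i}$ is a nonzero multiple of $y^{p^ik}$ plus terms of positive energy. Hence its quotient norm is $p^ik\alpha_y$, and \eqref{quasi} gives $v(\pi y^k)=k\alpha_y-k\beta+O(p^{-n})$. Choosing $y'$ for $-k$ in the same way,
\[
v(\pi(y^k*y'^{-k}))=k(\alpha_y-\alpha_{y'})+O(p^{-n}).
\]
By (F1), every coefficient of $y^k*y'^{-k}$ has valuation at least the integer nearest to $k(\alpha_y-\alpha_{y'})$. A class $x\in H^{>0}(M)$ has $v(x^3)\ge1$, so $v(\pi x)\ge1/3$. Thus the coefficient of $1$ attains the bound over $\K$, and therefore also over $\Lambda$.
\end{proof}

\subsection{The Maximum}
Add a constant to the Hamiltonian so that some $\alpha_y=0$. If $k$ is near a torsion point of $G$, then each $k\alpha_y$ is near a corresponding rational number. We call the difference the \emph{offset} of $y$. Dropping the offsets from $N_k$ gives a discrete filtration of $QH$, by \emph{level}. Its associated graded module $V_k$ is free over $\Z[\Gamma]$ on the $y^k$. The product induces maps $V_k\otimes V_l\to V_{k+l}$, and $V_0=H^*(M;\Z[\Gamma])$ has the cup product. In the same way, the basis $\hat y^{pk}$ defines a graded module $\Ww_{pk}$, with $\Ww_{pk}/u=V_{pk}/p$.

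\begin{lemma}\label{lowest}
For $k$ near the identity, exactly one generator has least offset, and it has $j_y(k)=0$. Over the fraction field of $\Z[\Gamma]$ it generates $V_k$ freely over $V_0$, and the other generators span $H^{>0}V_k$.
\end{lemma}

\begin{proof}
The generator $y^k$ of Proposition \ref{recur} is invertible over the fraction field, so it generates $V_k$ freely. By (F1), the hyperplane $H^{>0}V_k$ lies in the span of the generators whose offset is not least.
\end{proof}

In particular $G$ is not trivial, so $\Z$ embeds in it. Choose a primitive vector $\xi$ in the integer lattice of its Lie algebra, on which no nontrivial character among $\alpha_y-\alpha_{y'}$, $\theta_{y,i}$, $\theta_{y,1}+\theta_{y,2}$ vanishes. Let $\mu_y\in\Z$ be the value of $\alpha_y$ on $\xi$. If $y$ is not neutral, its \emph{weights} are the values of the $\theta_{y,i}$. A neutral generator is given the weights $(1,-1)$. Let $s_y$ be the sum of the weights.

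Let $\Cc$ be a short, narrow, convex open cone around the ray through $\xi$, on which these characters keep their signs. For $t\in\Q$, let $U(t,\pm)$ be the set of integers in $\exp(t\xi\pm\Cc)$ which are near $\exp(t\xi)$. We write $\pm\Cc$ for $U(0,\pm)$. Offsets increase with $\mu_y$ on $U(t,+)$ and decrease with $\mu_y$ on $U(t,-)$. They filter $V_k$, and the graded piece $\gr_\mu V_k$ is spanned by the generators with $\mu_y=\mu$.

By Lemma \ref{lowest}, $\mu$ is least at a single generator $y_0$ and greatest at a single generator $y_\infty$. We call the others \emph{intermediate}, and we normalize so that $\alpha_{y_0}=0$. Since $j_{y_0}=0$ on $\Cc$, duality gives $j_{y_0}=2$ on $-\Cc$. Both sets contain positive integers, so by (F0), $y_0$ is elliptic with two positive weights. This is our maximum. Likewise $y_\infty$ is elliptic with two negative weights. By (F2),
\begin{equation}\label{mult}
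y_0^k*y_0^l\equiv y_0^{k+l}\ \text{ modulo the other generators},\qquad k,l,k+l\in\Cc.
\end{equation}

\begin{prop}\label{seidel}
After shortening $\Cc$, the following hold for $l\in\Cc$.
\begin{enumerate}
\item $y_0^l*y_\infty^{-l}$ is a unit of $V_0$.
\item Each intermediate generator is neutral, or is elliptic with weights $(-a,b)$, where $a,b>0$ and $a\ne b$.
\item There is a filtration $H^2_{\ge\mu}$ of $H^2(M;\Z)$ by direct summands, independent of $l$, such that for $0<\mu\le\mu_{y_\infty}$ the $y^l$ with $\mu_y\ge\mu$ have the same span as $(H^2_{\ge\mu}\oplus H^4)\,y_0^l$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $c_l\in\Z[\Gamma]$ be the coefficient of $1$ in $y_0^l*y_\infty^{-l}$. It is nonzero. By \eqref{mult} and its analog for $y_\infty$, we have $c_{k+l}=c_kc_l$. Fix $k\in\Cc$ and an integer $n$. If $l\in\Cc$ is small enough then $k-nl\in\Cc$, so $c_l^n$ divides $c_k$. Taking $n$ larger than the number of irreducible factors of $c_k$, we see that $c_l$ is a unit.

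It follows that for every $k$, multiplication by $Z=y_0^l$ carries $N_k$ to $N_{k+l}$, with an error tending to zero as $l$ approaches the identity. By (F3), $\St$ multiplies norms by $p$ and is an isomorphism once $u$ is inverted. So for very small $l$, the operator $\QS_Z$ induces an isomorphism $\Ww_{pk}\to\Ww_{p(k+l)}$. The same holds for $y_\infty^{-l}$, up to a shift of level.

(2) Let $p$ be odd and let $x\in H^{2j}(M;\F_p[\Gamma])$. Write $x^{(p)}$ for the result of raising its coefficients to the power $p$. In $\Ww_{pl}$ we have
\begin{equation}\label{small}
\St(xZ)=(-u^{p-1})^j\QS_Z(x^{(p)}).
\end{equation}
So for intermediate $y$, the class $\St(y^l)$ is divisible by $u^{p-1}$, and $j_y(l)\ge1$. Likewise $j_y(-l)\ge1$. Thus $j_y=1$ on $\pm\Cc$, and (F0) gives the claim.

(3) Let $k\in U(t,\pm)$. If $l\in\Cc$ is small compared with the gaps between the offsets of $k$, then multiplication by $y_0^l$ and its inverse preserve the filtrations. Any two points of $U(t,\pm)$ are joined by a chain of such steps. For $t=0$ this and \eqref{mult} show that the filtration induced on $H^2\otimes\Z[\Gamma]$ does not depend on $l$. Now divide \eqref{small} by $u^{p-1}$ and put $u=0$. We see that mod $p$ this filtration is invariant under $x\mapsto x^{(p)}$, so it is defined over $\F_p$. As this holds for all odd $p$, it is defined over $\Z$.
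\end{proof}

The chains in the last paragraph give isomorphisms $\gr_\mu V_k\to\gr_\mu V_{k+l}$ whenever $k$ and $k+l$ lie in the same $U(t,\pm)$. We call them \emph{transport}. They do not depend on the chain, by \eqref{mult} and because $H^{>0}$ raises the filtration.

\begin{lemma}\label{coprime}
The weights of $y_0$ are coprime, and so are those of $y_\infty$.
\end{lemma}

\begin{proof}
Let $g$ divide both weights of $y_0$, and put $t=1/g$. For $k\in U(t,+)$ and $k'\in U(-t,+)$, (F2) shows that $y_0^k*y_0^{k'}$ generates $V_{k+k'}$. So $y_0^k$ and $y_0^{k'}$ are invertible, and $V_k$ is free of rank one over $V_0$ for all $k$ near $\exp(\pm t\xi)$. Hence all levels are integers, which means $\mu_yt\in\Z$. As in Lemma \ref{lowest}, each intermediate $y^k$ lies in $H^{>0}V_k$.

For generic rational $t'$ and $l$ near $\exp(t'\xi)$, (F1) shows that $H^{>0}$ annihilates $V_l$. So $y^k*y^l=0=y^{-k}*y^{-l}$. If $y$ is not neutral, then by (F2) the number $d_y(k)+d_y(l)-d_y(k+l)$ is neither $0$ nor $2$, so it is $1$. The function $t'\mapsto\{-at'\}+\{bt'\}$ therefore has period $t$. Its Fourier coefficients at $a$ and at $b$ are nonzero, so $at,bt\in\Z$.

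Thus $\exp(t\xi)$ is the identity. Since $\xi$ is primitive, $g=1$. The same argument applies to $y_\infty$.
\end{proof}

\subsection{Walls}
Let $\Ll$ be the preimage of $\Z$ in the Lie algebra of $G$. It is a dense subgroup containing $\xi$. We identify integers near the identity with their small lifts to $\Ll$.

Suppose $y$ is not neutral. A weight of $y$ is \emph{proper} if it does not divide the other weight. Call $t$ a \emph{wall} for $y$ if exactly one weight $w$ has $wt\in\Z$. We then say that $y$ is \emph{low} on $U(t,+)$ if $w>0$, and on $U(t,-)$ if $w<0$. Write $y^*$ for the coefficient of the generator $y$.

\begin{lemma}\label{track}
For each $y$ which is not neutral there is a homomorphism $A_y:\Ll\to\Gamma$ such that, wherever $y$ is low, transport by $l$ multiplies $y^*$ by $\pm Q^{A_y(l)}$. We have $A_{y_0}=0$, and for $l\in\Cc$:
\begin{enumerate}
\item $pt*y_0^l=\pm Q^{A_{y_\infty}(l)}y_\infty^l$.
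\item If $y$ is intermediate and its negative weight is proper, there is $X\in H^2(M;\Z)$ with $y^*(D*y_0^l)=\pm Q^{A_y(l)}X\cdot D$ for all $D\in H^2_{\ge\mu_y}$.
\item If $y$ is intermediate and its positive weight is proper, there is $X'\in H^2_{\ge\mu_y}$ with $X'*y_0^l=\pm Q^{A_y(l)}y^l$ in $\gr_{\mu_y}V_l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y$ be intermediate and low on $U(t,-)$. Take $k\in U(t,-)$ and $l\in\Cc$ with $k+l\in U(t,+)$. Then $d_y(k)+d_y(l)=d_y(k+l)$. By (F2), the zero energy product of $x\in\gr_{\mu_y}V_k$ and $x'\in\gr_{\mu_y}V_l$ has $y$-coefficient $y^*(x)y^*(x')$. Let $T$ be transport by a much smaller $l'\in\Cc$. Associativity gives
\[
y^*(Tx)\,y^*(x')=y^*(x)\,y^*(Tx').
\]
So $T$ multiplies $y^*$ by the same unit at $k$ and at $l$. Varying $k$ and $l$ separately, we see that this unit depends only on $l'$, and it is multiplicative in $l'$. Its exponent extends to the homomorphism $A_y$.

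If $y$ is low on $U(t,+)$, the same argument applies with $l\in-\Cc$. By duality, transport on $\Cc$ then multiplies the vector $y^l$ by the resulting unit. In both cases the unit is the diagonal entry at $y$ of transport on $\Cc$, so the two definitions agree. For $y_\infty$ take $k$ in $U(t,-)$ or in $\Cc$, and a small $l\in-\Cc$. For $y_0$ use (F2) directly.

We now have (1)--(3) up to a factor, or a class, with coefficients in $\Z[\Gamma]$ and independent of $l$. By \eqref{small} and (F3), replacing $l$ by $pl$ raises these coefficients to the power $p$, modulo $p$ and up to sign. So they are constant modulo every odd $p$, and hence are integers. In (1) the factor is a unit.
\end{proof}

Define $\sigma_y=-A_y(\xi)$.

\begin{prop}\label{wall}
Let $N\ge2$ and $t=1/N$. For each coset of $N\Gamma$, the number of $y$ low on $U(t,+)$ with $\sigma_y$ in that coset equals the corresponding number for $U(t,-)$.
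\end{prop}

\begin{proof}
Choose a large prime $p\equiv-1$ mod $N$, and work over the fraction field of $\F_p[\Gamma]$. Take $k^\pm\in U(t,\pm)$ very near $\exp(t\xi)$, and identify $V_{k^-}$ with $V_{k^+}$ by $Z=y_0^{k^+-k^-}$. This space has two filtrations, $F^-_\mu$ and $F^+_{\mu'}$. Let $W_{\mu\mu'}(k)$ be the image of $F^-_\mu\cap F^+_{\mu'}$ in $\gr_\mu V_{k^-}\oplus\gr_{\mu'}V_{k^+}$. A different choice of $k^\pm$ changes it by transport.

Now $pk^\pm\in U(-t,\pm)$, and $\QS_Z$ identifies $\Ww_{pk^-}$ with $\Ww_{pk^+}$. After inverting $u$, the map $\St$ is an isomorphism for both filtrations. The dimensions of their intersections can only increase at $u=0$. Doing this twice brings us back to $t$, so they do not increase. Hence
\[
W_{\mu\mu'}(pk)=\lim_{u\to0}\operatorname{diag}(C_yu^{\nu_y})\,W_{\mu\mu'}(k)^{(p)},
\]
up to the changes of basis in (F3). This limit is graded by $\nu_y$.

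Let $d,d'\in\frac1N\Z$ be the limiting values of $d_y(k^\pm)$ and $d_y(pk^\pm)$. As $p$ is large, $\nu_y=pd-d'$ determines both. The generator $y$ is low exactly when $d+d'=1$. So $W_{\mu\mu'}(pk)$ is the direct sum of a subspace $W$ of the low coordinates and a subspace of the others.

Apply the formula twice more. The limits are now trivial, and comparison with Lemma \ref{track} gives
\[
W^{(p^2)}=\operatorname{diag}(c_yQ^{B_y})\,W,\qquad c_y\in\F_p^\times,\qquad B_y=A_y\big((p^3-p)(\tilde k^\pm-\xi/N)\big),
\]
where $\tilde k^\pm\in\Ll$ is the lift of $k^\pm$ near $\xi/N$. Suppose $y$ and $y'$ both occur in a vector of $W$ of minimal support. Such a vector is determined up to scale by its support, so the ratio $\lambda$ of these two coordinates has $\lambda^{p^2-1}\in\F_p^\times Q^{B_y-B_{y'}}$. Thus $p^2-1$ divides $B_y-B_{y'}$, which says that $\sigma_y\equiv\sigma_{y'}$ mod $N$. Vectors of minimal support span $W$, so $W$ is graded by the cosets of $N\Gamma$.

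Finally, each $W_{\mu\mu'}$ defines an isomorphism between a subquotient of $\gr_\mu$ and a subquotient of $\gr_{\mu'}$. These subquotients are the successive quotients of filtrations of the two sides. Counting dimensions in each coset gives the result.
\end{proof}

\section{Localization}\label{localization}

In this section $p$ is a large prime, and \emph{bounded} means bounded independently of $p$. Put $R=\F_p[\Gamma]$.

\subsection{A Flat Connection}
Choose $k^\pm\in U(1/p,\pm)$ very near $\exp(\xi/p)$. Both lie in $\Cc$, while $pk^\pm\in\pm\Cc$ have gone once around the circle. So, evaluating on small lifts,
\begin{equation}\label{wind}
A_y(pk^+)=pA_y(k^+)+\sigma_y.
\end{equation}
Let $\Ww=\Ww_{pk^+}$. This module will play the role of equivariant cohomology. Put $h_y=C_y^{-1}u^{-\nu_y}\St(y^{k^+})\in\Ww[u^{-1}]$. By (F3),
\[
\hat y^{pk^+}=h_y+(\text{terms with larger }\mu).
\]
Here $\nu_y=(p-1)j_y+s_y$, where $j_y=0,1,2$ for $y_0$, an intermediate $y$, and $y_\infty$ respectively. So modulo $p$, the level of $h_y$ is $\mu_y$ and its degree is $j_y-s_y$.

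We can identify $\Ww_{pk^-}$ with $\Ww$ by $\QS_Z$, where $Z=y_0^{k^+-k^-}$. Then $\St(y^{k^-})$ corresponds to $\St$ of its transport, and $\hat y^{pk^-}$ involves only those $h_{y'}$ with $\mu_{y'}\le\mu_y$.

We claim that $\nabla$ acts on $\Ww$, with $\nabla h_y=0$. Indeed $\nabla_D\St(y^{k^+})=\QS_{y^{k^+}}(D)$. Write $D=\sum\kappa_i\St(x_i)$ for a graded basis $x_i$ of $H^*(M)$. The $\kappa_i$ have nonnegative valuation, and the coefficient of $\St(1)$ has positive valuation. Each $x_i\in H^{>0}$ raises $N_{k^+}$ by at least about $1/p$. So every term of $\sum\kappa_i\St(x_i*y^{k^+})$ has higher level than $h_y$.

\begin{lemma}\label{normal}
There is a homogeneous element of $\Ww$, generating $\Ww/u$ over $H^*(M;R)$, of the form
\[
w=h_{y_0}+u^{-1}\sum_{y\ \mathrm{intermediate}}f_yh_y+(u^{-2}f_\infty+u^{-1}f')h_{y_\infty},\qquad f_y,f_\infty,f'\in R.
\]
The Jacobian matrix $(\p_Df_y)$ is invertible over $R$. Define $P_D\in\operatorname{End}(H^2\otimes R)$ by $\p_D\p_Ef_y=\p_{P_DE}f_y$. Then
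\begin{equation}\label{hess}
(\p_D\p_E-\p_{P_DE})f_\infty=(D\cdot E)\,\psi,\qquad \psi=\pm Q^{A_{y_\infty}(pk^+)},
\end{equation}
and $f_\infty$ is a unit of $R$.
\end{lemma}

\begin{proof}
Let $\Ww'$ be spanned by the $\hat y^{pk^+}$ with $y\ne y_0$, and let $\Ww''$ be spanned by $h_{y_\infty}$. On $\Ww/u$ the operator $\nabla_D$ is cup product with $D$. So $\nabla$ is divisible by $u$ on $\Ww'/\Ww''$.

At level $n$, the operator $\nabla_\om$ multiplies the $h_y$-component by $u(n-\mu_y)$. Projecting to the eigenspaces of $\nabla_\om/u$ shows that the intermediate $h_y$ form a basis of $\Ww'/\Ww''$. Applying $\nabla_\om$ to a lift of $h_y$ shows that its $h_{y_\infty}$-coefficient has at most a simple pole. Applying $\nabla_\om$ to $\hat y_0^{pk^+}$ then bounds its poles as stated. Subtracting an element of $\Ww'$ gives $w$.

The $\nabla_Dw$ span $\Ww'/\Ww''$ modulo $u$, so the Jacobian is invertible. The element $\nabla_D\nabla_Ew-u\nabla_{P_DE}w$ lies in $\Ww''$, and modulo $u$ it equals $(D\cdot E)\,pt*w$. With Lemma \ref{track}(1) this gives \eqref{hess}. In particular $f_\infty\ne0$.

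In the basis $\hat y^{pk^-}$, only $\hat y_\infty^{pk^-}$ has an $h_{y_\infty}$-component, and that component is a unit times a power of $u$. The other basis elements reduce into $H^{>0}(\Ww/u)$. Since $w$ is a generator, the lowest term $f_\infty$ of its $h_{y_\infty}$-coefficient is a unit.
\end{proof}

\begin{lemma}\label{bounded}
There is an invertible matrix $\Phi$, whose entries are rational functions of bounded degree in the $Q^A$, with $\p_D\Phi=\Phi P_D$.
\end{lemma}

\begin{proof}
Choose a basis $x_y$ of $H^*(M;\Z)$ adapted to Proposition \ref{seidel}(3), with $x_{y_0}=1$ and $x_{y_\infty}=pt$. The $x_y*y_0^{k^+}$ are an orthogonal basis for $N_{k^+}$. Pull everything back by $\QS_{y_0^{k^+}}$. Then, with $u$ inverted, the vectors
\[
v_y=(-u^{p-1})^{-j_y}\St(x_y)=x_y+(\text{terms of positive area})
\]
form an orthogonal basis, with $v_y$ of level $\mu_y$. Their classes in $\Ww[u^{-1}]$ are horizontal.

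Below area $p$, the equation $[\nabla_\om,\QS_x]=0$ determines $\QS_x$ recursively from the quantum product. So the terms of $v_y$ of area at most $\mu_{y_\infty}$ involve a bounded set of classes and, by homogeneity, bounded powers of $u$.

Let $K$ be the fraction field of $\F_p[\ker\om]$, and let $T$ be a monomial of area one. Terms of positive area have positive level. So over $K$, the level zero part of $\Ww$ consists of the leading terms of those sums
\[
\sum_y\sum_{i=0}^{\mu_y}a_{y,i}T^{i-\mu_y}v_y,\qquad a_{y,i}\in K((u)),
\]
whose terms of nonpositive area are regular at $u=0$. This is a linear condition of bounded size, with coefficients of bounded degree. By Gaussian elimination, $\Ww$ has a basis of bounded degree in the frame $v_y$.

The lattice $\Ww'/\Ww''$ is stable under $\nabla/u$. So the coefficients of its reduced echelon basis are annihilated by every $\p_D$, and that basis is horizontal. Let $\Phi$ be the matrix, in this basis and modulo $u$, of $D\mapsto\nabla_Dw$. It is unchanged if $w$ is replaced by any element of $\Ww$ with the same $h_{y_0}$-component. Therefore it has bounded degree.
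\end{proof}

\begin{lemma}\label{constant}
The matrices $P_D$ have entries in $\F_p$, and $\psi/f_\infty\in\F_p$.
\end{lemma}

\begin{proof}
Let $\delta$ and $\delta'$ be the exponents of the monomials $\psi$ and $f_\infty$. The $P_D$ define the flat, torsion free connection with affine coordinates $f_y$. By \eqref{hess}, the Hessian of $f_\infty$ is $\psi$ times the intersection form. The symmetry of third derivatives then says that
\[
S(D,E,E')=P_DE\cdot E'+(D\cdot E)(\delta\cdot E')
\]
is totally symmetric. The Jacobian determinant is a monomial, so $\operatorname{tr}P_D$ is constant. Hence the trace of $S$ is constant. Dividing \eqref{hess} by $f_\infty$ gives
\[
(\delta'\cdot D)(\delta'\cdot E)-\delta'\cdot P_DE=(D\cdot E)\,\psi/f_\infty.
\]
Taking the trace shows that $\psi/f_\infty$ is constant. So $\delta'=\delta$, and the same equation shows that $S(\cdot,\cdot,\delta)$ is constant.

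Write $P_DE=S_DE-(D\cdot E)\delta$, with $S_D$ self-adjoint. By what we have just shown, $[P_D,P_E]-[S_D,S_E]$ is constant. The self-adjoint part of the flatness equation therefore says that $\p_DS_E-\p_ES_D$ is constant.

Suppose $Q^A$ occurs in $S$ with $A\ne0$. The class $A$ is bounded by Lemma \ref{bounded}, and $\om(A)=0$ by homogeneity. Since $b^+=1$, we have $A\cdot A<0$, and so $A\cdot A\not\equiv0$ mod $p$. By the previous paragraph, the coefficient of $Q^A$ in $S$ is a multiple of $A\otimes A\otimes A$. It is also traceless, so it vanishes.
\end{proof}

\subsection{Euler Numbers}

\begin{prop}\label{abbv}
One can define $\sigma_y\in\Gamma$ for the neutral generators so that the following hold. For all $y$ we have $\om(\sigma_y)=-\mu_y$ and $c_1(\sigma_y)=s_y-s_{y_0}$. For distinct $y,y',y''$, the integer $e_y=(\sigma_y-\sigma_{y'})\cdot(\sigma_y-\sigma_{y''})$ is nonzero and depends only on $y$. The identities of Definition \ref{formal}(d) hold with $e_y$ in place of $w_yw'_y$.
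\end{prop}

\begin{proof}
Define operators on $H^*(M;\F_p)$ by
\[
R_D1=D,\qquad R_DE=(D\cdot E)\,pt+P_DE,\qquad R_Dpt=D(\sigma_{y_\infty})\,pt.
\]
The matrix $\Psi$ with rows $(1,0,0)$, $(f_y,\p f_y,0)$ and $(f_\infty,\p f_\infty,\psi)$ is invertible, and $\p_D\Psi=\Psi R_D$. So the $R_D$ commute, and $R_D^p=R_D$ because $\p_D^p=\p_D$. The vector $1$ is cyclic. Hence $H^*(M;\F_p)$ is identified with the ring of functions on a set $\Sigma\subset\Gamma/p$ of $\chi$ distinct points, and $H^0\oplus H^2$ with the affine functions.

The coefficient of $pt$ is a functional $\int$ whose kernel is the space of affine functions, and $\int DE=D\cdot E$. The pairing $\int ff'$ is nondegenerate by Poincar\'e duality. So $\int f=\sum_\sigma f(\sigma)/e_\sigma$ with all $e_\sigma\in\F_p^\times$. The function equal to $e_\sigma$ at $\sigma$, to $-e_{\sigma'}$ at $\sigma'$, and to zero elsewhere is affine. Integrating it against $D$ shows that its linear part is $\sigma-\sigma'$. Thus $e_\sigma=(\sigma-\sigma')\cdot(\sigma-\sigma'')$.

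The points of $\Sigma$ are $0$, $\sigma_{y_\infty}$, and the joint eigenvalues of $P$. If $X$ is an eigenvector with eigenvalue $\sigma$, then a nonzero entry $f$ of $\Phi X$ has $\p_Df=D(\sigma)f$. Its leading exponent is a bounded lift of $\sigma$ to $\Gamma$. As $p$ is large, all our identities hold over $\Q$ for these lifts. The rows of $\Psi$ are homogeneous in area and degree, so the values of $(\om,c_1)$ on $\Sigma$ are the pairs $(-\mu_y,s_y-s_{y_0})$, with multiplicity.

It remains to label $\Sigma$. Let $y$ be intermediate and not neutral. For $D\in H^2_{\ge\mu_y}$,
\begin{equation}\label{jac}
\p_Df_y=y^*(D*y_0^{pk^+}).
\end{equation}
The Jacobian and $P$ are block triangular for the filtration by $\mu$. By Lemma \ref{track} and \eqref{wind}, in the diagonal block either row $y$ of the Jacobian is a left eigenvector of $P$ with eigenvalue $\sigma_y$, or column $y$ of its inverse is a right eigenvector with that eigenvalue. These rows and columns belong to dual bases, and the spectrum is simple. So the $\sigma_y$ are distinct points of $\Sigma$. They have the stated values of $\om$ and $c_1$, since $\sigma_y$ occurs mod $p$ as an exponent in $f_y$. Assign the remaining points to the neutral generators according to $(\om,c_1)$.
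\end{proof}

The next two lemmas compare the bases coming from $k^+$ and $k^-$. This is where the factorials in (F3) are used.

\begin{lemma}\label{extreme}
If $y$ is $y_0$ or $y_\infty$, then $e_y$ is the product of the weights of $y$.
\end{lemma}

\begin{proof}
The function on $\Sigma$ equal to $e_y$ at $\sigma_y$ and to zero elsewhere has $pt$-coefficient $1$. Forming the corresponding combination of $\psi h_{y_\infty}$, $u\nabla_Dw$ and $u^2w$, we get
\[
pt*w\equiv e_{y_\infty}f_\infty h_{y_\infty}\equiv e_{y_0}u^2h_{y_0}\quad\bmod u\Ww.
\]
So in both cases, $pt$ times a generator of $\Ww/u$ is $e_yu^2$ times its $h_y$-component.

Let the weights of $y$ be $\pm(a,b)$. Label $k^\pm$ as $k,k'$ so that $d_y(pk)$ is near $0$ and $d_y(pk')$ is near $2$. Put $l=k-k'$, and identify $\Ww_{pk'}$ with $\Ww_{pk}$ by $\QS_{y^l}$. By (F2), this takes $\St(y^{k'})$ to $\St(y^k)$. Also by (F2), $y^{pk'}=y^{pk}*y^{-pl}$, and by duality $y^{pl}*y^{-pl}=pt$. So modulo $u$ our identification takes $\hat y^{pk'}$ to $y^{pl}*y^{pk'}=pt*y^{pk}$.

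Comparing $h_y$-components gives $e_y\equiv C_y(k)/C_y(k')$ mod $p$. For $y_0$ and $y_\infty$ respectively, this ratio is
\[
\frac{a!\,b!}{(a-1)!\,(b-1)!}\qquad\text{and}\qquad\frac{(p-a)!\,(p-b)!}{(p-a-1)!\,(p-b-1)!}.
\]
Both are congruent to $ab$, and $e_y$ is bounded.
\end{proof}

\begin{lemma}\label{middle}
Let $y$ be intermediate with weights $(-a,b)$, where $a$ does not divide $b$. Then $e_y=m^+m^-$ for integers with $m^+/m^-=\pm a/b$, having the following property. Suppose $y'\ne y$ and $\sigma_{y'}\equiv\sigma_y$ mod $N$. Then $N$ divides $m^+$ if $\mu_{y'}<\mu_y$, and $N$ divides $m^-$ otherwise.
\end{lemma}

\begin{proof}
Write $\doteq$ for equality up to a factor $\pm Q^A$. Take $X$ from Lemma \ref{track}(2). Since $y^*$ is onto, we can fix $D\in H^2_{\ge\mu_y}$ with $X\cdot D=1$. Put
\[
m^+=D(\sigma_y),\qquad m^-=X(\sigma_y-\sigma_{y_\infty}).
\]

Because $\p_D\Psi=\Psi R_D$, the $f_{y'}$ with a given value of $\mu$ are combinations of the monomials $Q^{\sigma_{y''}}$ with that value. The matrix of coefficients is invertible and is annihilated by every $\p_D$. We have $\p_Df_{y'}=0$ when $\mu_{y'}<\mu_y$, and so
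\begin{equation}\label{below}
D(\sigma_{y'})=0\quad\text{if }\mu_{y'}<\mu_y.
\end{equation}
By \eqref{jac} and Lemma \ref{track}(2), $f_y$ involves only $Q^{\sigma_y}$, and $m^+f_y\doteq1$.

The dual form of Lemma \ref{track}(2) says that $y^{pk^-}\doteq X*y_\infty^{pk^-}$ modulo generators with smaller $\mu$. By Proposition \ref{seidel}(1), under our identification $y_\infty^{pk^-}\doteq y_0^{pk^+}$ modulo $H^{>0}$. So, modulo $\Ww''+u\Ww'$ and terms with smaller $\mu$, we have $\hat y^{pk^-}\doteq\nabla_Xw+cuw$ for some $c\in R$.

The left side has no $h_{y_\infty}$-component. The $u^{-1}$ term of that component on the right must vanish, so $c=-X(\sigma_{y_\infty})$. Next compare the $u^0$ terms $(\p_X+c)f_{y'}$ of the other components. They vanish when $\mu_{y'}>\mu_y$. For $\mu_{y'}=\mu_y$ they form a monomial times a horizontal vector, so they involve only one point of $\Sigma$. Transport from $k^-$ to $k^+$ preserves $y^*$ up to $\doteq$, so the $h_y$-component gives
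\[
m^-f_y\doteq\frac{C_y(k^+)}{C_y(k^-)}=\frac{(p-a-1)!\,b!}{(p-a)!\,(b-1)!}=-\frac ba\ne0.
\]
Hence that one point is $\sigma_y$, we have $m^+/m^-=\pm a/b$, and
\begin{equation}\label{above}
X(\sigma_{y'}-\sigma_{y_\infty})=0\quad\text{if }y'\ne y\text{ and }\mu_{y'}\ge\mu_y.
\end{equation}
All the integers involved are bounded, so these congruences are equalities. Equations \eqref{below} and \eqref{above} give the divisibility statement. With Proposition \ref{abbv} they also give $1=X\cdot D=m^+m^-/e_y$.
\end{proof}

\bigskip
\noindent\emph{Proof of Theorem \ref{data}}:
\medskip

We have the classes $\sigma_y$ and the weights $w_y,w'_y$, and conditions (a) and (c) of Definition \ref{formal} hold.

We first pair off the proper weights, $N$ at $y$ with $-N$ at $y'$, so that $\sigma_y\equiv\sigma_{y'}$ mod $N$. For such a pair $s_y\equiv s_{y'}$ mod $N$, so the remaining weights agree mod $N$. Proceed by downward induction on $N$. A pair already formed, of weight a multiple of $N$, contributes equally to the two sides of Proposition \ref{wall}. What remains of that proposition is the required pairing for $N$.

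Next we show that
\begin{equation}\label{ineq}
|e_y|\ge|w_yw'_y|\qquad\text{for intermediate }y.
\end{equation}
For neutral $y$ this only says that $e_y$ is a nonzero integer. Otherwise let the weights be $(-a,b)$. Reversing $\xi$ interchanges $a$ and $b$, and leaves $e_y=(\sigma_y-\sigma_{y_0})\cdot(\sigma_y-\sigma_{y_\infty})$ unchanged. So we may assume $a>b$. Then $-a$ is proper and has a partner. By Lemma \ref{middle}, $a$ divides $m^+$ or $m^-$. In either case $|m^+|\ge a$ and $|m^-|\ge b$.

We now use the classical cancellation of poles in the equivariant Todd genus \cite{ah}. Let $g_y=\gcd(w_y,w'_y)$, and for each $g$ put
\[
\tau_g(x)=\sum_{g_y=g}\frac1{(1-x^{w_y/g})(1-x^{w'_y/g})}.
\]
Paired weights belong to generators with the same $g_y$. At a root of unity other than $1$, each pole of a summand is simple, comes from a proper weight, and is cancelled by its partner. So $\tau_g$ has a pole only at $x=1$, and
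\[
\tau_g(x)=\frac{\tau_g(0)+\tau_g(\infty)}2+c'\,\frac{1+x}{1-x}+c\,\frac{x}{(1-x)^2},\qquad c=\sum_{g_y=g}\frac{g^2}{w_yw'_y}.
\]
Only $y_0$ contributes at $x=0$ and only $y_\infty$ at $x=\infty$, each with value $1$. Put $x=e^z$, compare constant terms at $z=0$, and sum over $g$. The result is
\[
\sum_y\frac{g_y^2+s_y^2}{w_yw'_y}=12-\chi.
\]
On the other hand, Proposition \ref{abbv} gives
\[
\sum_y\frac{1+s_y^2}{e_y}=c_1^2=12-\chi.
\]
By Lemmas \ref{coprime} and \ref{extreme}, the terms for $y_0$ and $y_\infty$ in these two sums agree. For intermediate $y$ we have $w_yw'_y<0$, so by \eqref{ineq} the term in the first sum is at most the term in the second. All terms must therefore agree. Thus $g_y=1$ and $e_y=w_yw'_y$ for every $y$.

So the weights are coprime, (d) holds, and every weight other than $\pm1$ is proper and has been paired. Finally, suppose the weight $-a$ at $y$ is paired with $a$ at $y'$, and that $\mu_{y'}\ge\mu_y$. Then $y$ is intermediate, with weights $(-a,b)$. Since $e_y=-ab$, Lemma \ref{middle} gives $m^-=\pm b$ and shows that $a$ divides $b$. This is impossible, so (b) holds. \qed

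\end{document}
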